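\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dfn}[1]{\emph{#1}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\bS}{\mathbf S}
\newcommand{\bR}{\mathbf R}
\newcommand{\h}{\mathbf H}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Entanglement Membranes from Demazure Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the entanglement membrane formula, conjectured by Nahum, Ruhman, Vijay, and Haah and by Jonay, Huse, and Nahum, for one-dimensional brickwork circuits with Haar-random gates of any fixed local dimension. On ballistic scales, the von Neumann entanglement profile evolves by min-plus convolution with a deterministic convex line tension. This holds for all initial states whose entanglement spectra concentrate, and it holds for random Clifford gates as well. In particular, the entanglement velocity exists. For product initial states, we obtain the minimal-cut formula for every finite union of intervals. We also attach a permuton to each unitary operator on a chain and show that the limiting permutons of random circuits form a semigroup under the Demazure product.

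The proof divides the circuit into order-convex pieces and recombines them using an approximate version of the min-plus formula for the Demazure product.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Entanglement Profiles}
Fix an integer $q\geq2$. Logarithms are taken in base $q$. Let $\varphi$ be a unit vector in a tensor product whose factors are split into two groups; such a splitting is a \dfn{cut}. Let $\lambda_1\geq\lambda_2\geq\cdots$ be the eigenvalues of the reduced density matrix of either group. Choose an index $\mathbf j$ with $\PP(\mathbf j=j)=\lambda_j$, and put $\bS=-\log\lambda_{\mathbf j}$. The mean of $\bS$ given $\varphi$ is the \dfn{von Neumann entropy} of the cut.

For a sequence of possibly random vectors in spaces of dimension $q^{O(n)}$, we say that a cut \dfn{concentrates at} $a$ if $\bS/n\to a$ in probability. In that case, the von Neumann entropy divided by $n$ tends to $a$ in $L^1$.

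Let $\HH=(\mathbb C^q)^{\otimes n}$ be a chain with sites $[n]=\{1,\ldots,n\}$. We allow idle systems $\HH_L$ and $\HH_R$ of dimension at most $q^n$ at its two ends; they may be trivial. For a vector in $\HH_L\otimes\HH\otimes\HH_R$, the cut $A\subseteq[n]$ separates $\HH_L$ and the sites in $A$ from everything else. A set $B\subseteq[0,1]$ stands for the cut $\{i:i/n\in B\}$. A sequence $(\psi_n)$ of unit vectors has \dfn{profile} $h\colon[0,1]\to\mathbb R$ if the cut $[0,x]$ concentrates at $h(x)$ for every $x$. Product states have profile $0$. Stabilizer states have flat spectra, so they have a profile whenever their normalized entropies converge.

\subsection{The Demazure Product}
A \dfn{permuton} is a probability measure on $[0,1]^2$ whose marginals are uniform. Its \dfn{height function} is $\h_\mu(x,y)=\mu([x,1]\times[0,y])$. Under the Demazure product of permutations, height functions multiply in the min-plus semiring \cite{CP,Pflueger,Tiskin}:
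\begin{equation}\label{eq:star}
\h_{\mu\star\nu}(x,y)=\min_{0\leq\gamma\leq1}\bigl(\h_\mu(\gamma,y)+\h_\nu(x,\gamma)\bigr).
\end{equation}
Defant \cite{Defant} showed that this rule survives scaling limits and so defines a product of permutons. He used it to pass from one initial condition to all others, and to treat complicated shapes by dividing them into order-convex pieces. We apply this strategy to quantum circuits.

\subsection{Random Circuits and the Membrane Conjecture}
For each pair of integers $(x,u)$ with $1\leq x\leq n-1$, $u\geq1$, and $x+u$ odd, choose an independent random unitary \dfn{gate} acting on sites $x$ and $x+1$. The gates are Haar distributed on $\mathrm U(q^2)$. When $q$ is prime, they may instead all be uniform in the two-site Clifford group. The \dfn{brickwork circuit} $U_m$ applies the gates with $u\leq m$ in order of increasing $u$.

Nahum, Ruhman, Vijay, and Haah \cite{NRVH} found that, in the limit $q\to\infty$, a gate updates the entropy by the rule $S(x)\mapsto\min\{S(x-1),S(x+1)\}+1$. This is also how a generator acts on height functions under the Demazure product. They conjectured that a coarse-grained minimal-cut formula holds for finite $q$. Jonay, Huse, and Nahum \cite{JHN} formulated this as a variational principle involving a \dfn{line tension}, which is now called the \dfn{entanglement membrane} picture.

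For finite $q$, the average purity can be computed exactly \cite{NVH,KRPS}. It gives the \dfn{purity velocity} and the \dfn{butterfly velocity}
\[v_2=\log\frac{q^2+1}{2q}\qquad\text{and}\qquad v_B=\frac{q^2-1}{q^2+1},\]
but it provides only a lower bound for the von Neumann entropy. Zhou and Nahum \cite{ZN} studied R\'enyi entropies using replicas and an expansion in $1/q$. Minimal-cut theorems are known for random tensor networks whose bond dimension tends to infinity \cite{HNQTWY,CLPWW}, and exact results are known for special gates such as dual-unitary ones \cite{BKP,RRC}. To our knowledge, even the existence of a limiting growth rate for the von Neumann entropy of an evolved product state has not been proved for Haar circuits with fixed $q$. Our main result establishes the variational principle.

\begin{theorem}\label{thm:main}
There is an even convex function $\EE\colon\mathbb R\to(0,\infty)$, depending only on the gate distribution, with the following property. If a deterministic sequence $(\psi_n)$ has profile $h_0$, then for every $t>0$, the sequence $(U_{\lfloor tn\rfloor}\psi_n)$ has profile
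\begin{equation}\label{eq:main}
h_t(y)=\min\left\{h_0(0)+y,\ \ h_0(1)+1-y,\ \ \min_{0\leq x\leq1}\left(h_0(x)+t\,\EE\Bigl(\frac{y-x}{t}\Bigr)\right)\right\}.
\end{equation}
Moreover, $\EE(v)=|v|$ for $|v|\geq v_B$, and $\EE(v)>|v|$ for $|v|<v_B$. The \dfn{entanglement velocity} $v_E=\EE(0)$ satisfies $v_2\leq v_E\leq v_B$.
\end{theorem}

For product states, \eqref{eq:main} becomes $h_t(y)=\min\{y,1-y,v_Et\}$. In this case, we can handle more general cuts. Let $B\subseteq[0,1]$ be a finite union of intervals, and let $w(B)$ be the number of its boundary points in $(0,1)$. These points divide $[0,1]$ into intervals, which we call the \dfn{cells} of $B$.

\begin{theorem}\label{thm:intervals}
Suppose each $\psi_n$ is a product state. The cut $B$ of $U_{\lfloor tn\rfloor}\psi_n$ concentrates at
\[\min_A\bigl(v_Et\,w(A)+|A\triangle B|\bigr),\]
where $A$ ranges over the unions of cells of $B$.
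\end{theorem}

\subsection{Permutons from Circuits}
The \dfn{Choi vector} $|V\rangle\in\HH\otimes\HH$ of an operator $V$ on $\HH$ is obtained by applying $V$ to one half of the standard maximally entangled unit vector. It has $n$ input sites and $n$ output sites. Its cut $(A,B)$ separates the inputs in $A$ and the outputs in $B$ from the other sites. We abbreviate the cut $([x],[y])$ to $(x,y)$.

For unitary $U$, let $d_U(x,y)$ be the von Neumann entropy of this cut. Strong subadditivity implies that there is a permuton $\pi_U$, of constant density on each grid square of side $1/n$, with
\[\h_{\pi_U}(x/n,y/n)=\frac{d_U(x,y)+y-x}{2n}.\]
When $U$ permutes the sites, this is the usual permuton of the permutation.

\begin{theorem}\label{thm:permuton}
For $t>0$, let $d_t(x,y)=\min\{x+y,\,2-x-y,\,t\EE((y-x)/t)\}$. The permutons $\pi_{U_{\lfloor tn\rfloor}}$ converge in probability to the permuton $\mu_t$ with height function $\frac12(d_t(x,y)+y-x)$. We have $\mu_t\star\mu_{t'}=\mu_{t+t'}$ for all $t,t'>0$.
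\end{theorem}

In this notation, \eqref{eq:main} reads $h_t(y)=\min_x(h_0(x)+d_t(x,y))$. Other one-parameter families of permutons under $\star$ are studied in \cite{PT}.

The rule \eqref{eq:star} fails for individual unitaries, as the product $U^{-1}U$ shows. We prove two substitutes for it. The first (Lemma~\ref{lem:product}) gives upper bounds on entanglement, the existence of $\EE$, and the concentration of spectra. The second (Proposition~\ref{prop:glue}) is a min-plus formula for purities in which $\gamma$ ranges over subsets of sites. To use it, we first truncate the spectra of large squares of gates so that their purities detect von Neumann entropy. We then bound the minimum by a flow, in the spirit of the bit threads of Freedman and Headrick \cite{FH}.

\subsection{Outline}
Section~\ref{sec:prelim} collects facts about cuts and shapes. Section~\ref{sec:walls} proves the min-plus formula for purities, and Section~\ref{sec:tension} constructs the line tension. Section~\ref{sec:flows} proves the lower bound and deduces the three theorems. Section~\ref{sec:conclusion} lists some remaining questions.

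\section{Preliminaries}\label{sec:prelim}

We use three properties of the gate distribution. It is invariant under multiplication by one-site Pauli (clock and shift) operators. It is invariant under exchanging the two sites. Its second moments agree with those of Haar measure; see \cite{GAE} for the Clifford case.

For a cut of a unit vector $\varphi$, put $\bR=\lceil\log\mathbf j\rceil$. For a fixed $\varphi$ and an integer $r\geq0$, the Eckart--Young theorem gives
\begin{equation}\label{eq:EY}
\PP(\bR>r)=\min\{\|\varphi-\varphi'\|^2:\varphi'\text{ has Schmidt rank at most }q^r\}.
\end{equation}
Since $\lambda_j\leq1/j$, we have $\bR\leq\bS+1$. Also, $\PP(\bS>\bR+r)\leq q^{-r}\sum_j1/j=O(nq^{-r})$. We may therefore use $\bR$ in place of $\bS$ when discussing concentration. Write $\preceq$ for stochastic domination. Moving one site across a cut multiplies Schmidt ranks by at most $q$, so the new variable $\bR'$ satisfies
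\begin{equation}\label{eq:move}
\bR'\preceq\bR+1.
\end{equation}
In particular, profiles are $1$-Lipschitz.

The \dfn{purity} of a cut of a vector, which need not be normalized, is $\tr\rho^2$, where $\rho$ is the reduced density matrix. We write $Z_\psi(A)$ for the purities of $\psi$ and $Z_V(A,B)$ for those of $|V\rangle$. Tracing out one site multiplies $\tr\rho^2$ by at most $q$. Applying this fact on both sides of the cut yields
\begin{equation}\label{eq:lip}
Z_\psi(A')\leq q^{|A\triangle A'|}Z_\psi(A),
\end{equation}
and likewise in each argument of $Z_V$.

A \dfn{slice} is a function $\Lambda\colon\{0,\ldots,n\}\to\mathbb Z$ with steps $\pm1$ such that $\Lambda(x)\equiv x\pmod 2$. The \dfn{flat slice} at time $m$ is the slice with values in $\{m,m+1\}$. For slices $\Lambda\leq\Lambda'$, the gates $(x,u)$ with $\Lambda(x)<u<\Lambda'(x)$ form an order-convex shape. Let $U(\Lambda,\Lambda')$ be their product. For $\Lambda\leq\Lambda'\leq\Lambda''$, we have $U(\Lambda,\Lambda'')=U(\Lambda',\Lambda'')U(\Lambda,\Lambda')$.

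Consider the cut $(x,y)$ of $U(\Lambda,\Lambda')$. Define
\[\Lambda_1=\min\{\Lambda',\,\Lambda(x)+|\cdot-x|\}\qquad\text{and}\qquad\Lambda_2=\max\{\Lambda_1,\,\Lambda'(y)-|\cdot-y|\}.\]
Since $\Lambda_1(x)=\Lambda(x)$, no gate below $\Lambda_1$ crosses the input cut. Since $\Lambda_2(y)=\Lambda'(y)$, no gate above $\Lambda_2$ crosses the output cut. Deleting these gates does not change the spectrum. What remains is the possibly empty tilted rectangle with bottom vertex $(x,\Lambda(x))$ and top vertex $(y,\Lambda'(y))$. Thus, if this rectangle fits in the chain, the law of $\bR$ depends only on the displacement
\[z=(y-x,\ \Lambda'(y)-\Lambda(x)).\]
We write $\bR(z)$ for a variable with this law. Here $z$ ranges over $\mathbb L=\{(x,u)\in\mathbb Z^2:u\geq0,\ x+u\text{ even}\}$.

\section{A Min-Plus Formula for Purities}\label{sec:walls}

\subsection{Domain Walls}
We recall the standard second-moment calculus \cite{NVH,KRPS}. Give the operators on $\HH\otimes\HH$ the inner product $\langle X,Y\rangle=q^{-2n}\tr(X^*Y)$. Let $F_A$ swap the two copies of each site in $A$, so that $\langle F_A,F_{A'}\rangle=q^{-|A\triangle A'|}$. Given a vector $\psi$, an operator $V$, and a set $B$, put
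\[X=q^{2n}\tr_{L,R}\bigl((\psi\psi^*)^{\otimes2}F_L\bigr)\qquad\text{and}\qquad Y=(V^*)^{\otimes2}F_BV^{\otimes2},\]
where $F_L$ swaps the two copies of $\HH_L$. Then
\[Z_\psi(A)=\langle X,F_A\rangle,\qquad Z_V(A,B)=\langle F_A,Y\rangle,\qquad Z_{V\psi}(B)=\langle X,Y\rangle.\]

A \dfn{wall} of $A$ is an index $x\in[n-1]$ such that $A$ contains exactly one of $x$ and $x+1$. Let $w(A)$ be the number of walls. Averaging the conjugation by two copies of a gate at $x$ gives an orthogonal projection $\TT_x$. On sites $x$ and $x+1$, it projects onto the span of the identity and the swap of both sites. Hence $\TT_x$ fixes $F_A$ unless $x$ is a wall of $A$, in which case
\begin{equation}\label{eq:wall}
\TT_xF_A=\kappa\bigl(F_{A\cup\{x,x+1\}}+F_{A\setminus\{x,x+1\}}\bigr),\qquad\kappa=\frac{q}{q^2+1}.
\end{equation}
If $R$ is a product of independent gates, let $\TT_R$ be the corresponding product of projections. Averaging over $R$ gives
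\[\E Z_{R\psi}(A)=\langle X,\TT_R^*F_A\rangle\qquad\text{and}\qquad\E Z_{VR}(A,B)=\langle\TT_RF_A,Y\rangle.\]

Say that $R$ is \dfn{$D$-deep} if its sequence of gates splits into $D$ consecutive factors, each containing a gate at every $x\in[n-1]$. Every circuit is considered $0$-deep. For a function $g$ on the integers, write
\[g[A]=\sum_{i\in A}\bigl(g(i)-g(i-1)\bigr).\]
This sum telescopes, so $|g[A]|\leq(w(A)+2)\max|g|$.

\begin{lemma}\label{lem:walls}
Suppose the increments $s_i=g(i)-g(i-1)$ satisfy $\kappa(q^{s_i}+q^{-s_j})\leq\theta<1$ whenever $|i-j|=1$. If $R$ is $D$-deep, then $\TT_RF_A=\sum_{A'}W(A,A')F_{A'}$, where $W(A,A')$ is nonnegative, vanishes when $w(A')>w(A)$, and satisfies
\[\sum_{A'}W(A,A')\,q^{\pm g[A']}\,\theta^{-Dw(A')/2}\leq q^{\pm g[A]}\]
for either choice of sign. The same statement holds for $\TT_R^*$.
\end{lemma}

\begin{proof}
Expand the product using \eqref{eq:wall}, and call each use of that rule a move. A move multiplies the total mass, weighted by $q^{\pm g[\cdot]}$, by at most $\theta$. Therefore, the weighted mass remains at most $q^{\pm g[A]}$ even if each move receives an extra factor $\theta^{-1}$.

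A move deletes the wall at $x$ and toggles the presence of a wall at no more than one neighbor of $x$. Thus, the number of walls never increases. In a history ending at $A'$, each of the $D$ factors begins with at least $w(A')$ walls. Each of these walls is deleted at some point during that factor, and one move deletes at most two walls. The history therefore has at least $Dw(A')/2$ moves. Taking adjoints only reverses the order of the gates.
\end{proof}

\subsection{Gluing}
After taking negative logarithms, the next result is an inequality of the same form as \eqref{eq:star}.

\begin{proposition}\label{prop:glue}
For each $\delta>0$, there is a constant $C$ with the following property. Let $\psi$, $R$, and $V$ be independent, where $\psi$ is a bounded random vector, $V$ is a bounded random operator, and $R$ is a $D$-deep circuit with $D\geq\delta n$. Then for all $B\subseteq[n]$,
\[\E Z_{VR\psi}(B)\leq q^{C\sqrt n}\max_{A\subseteq[n]}\ \E Z_{R\psi}(A)\;\E Z_V(A,B).\]
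\end{proposition}

\begin{proof}
Let $M$ be the maximum on the right. Replace $X$ and $Y$ by their expectations, so the left side is $\langle\TT_RX,Y\rangle$. Every site meets a gate of $R$, so $\TT_R$ absorbs the orthogonal projection onto $\mathcal F=\operatorname{span}\{F_A\}$ on both sides. We may thus assume $X,Y\in\mathcal F$.

The Gram matrix of the basis $(F_A)$ is a tensor power. The inverse of one factor is
\begin{equation}\label{eq:gram}
\frac1{1-q^{-2}}\begin{pmatrix}1&-q^{-1}\\-q^{-1}&1\end{pmatrix},
\end{equation}
and the absolute values of its entries sum to at most $4$. Put $a=\max_A\langle X,F_A\rangle$ and $b=\max_A\langle F_A,Y\rangle$. Then the coefficients of $X$ in this basis have $\ell^1$-norm at most $4^na$, and $\|Y\|\leq2^nb$. Since $Z_{R\psi}(\emptyset)=Z_\psi(\emptyset)$, it follows from \eqref{eq:lip} that $ab\leq q^{2n}M$.

Write $\TT_RX=X_1+X_2$, where $X_1$ collects the basis terms with at most $k$ walls. Lemma~\ref{lem:walls} with $g=0$ and $\theta=2\kappa$ gives $\|X_2\|\leq4^n(2\kappa)^{Dk/2}a$. We can therefore choose $k$, depending only on $\delta$ and $q$, so that $\|X_2\|\,\|Y\|\leq M$.

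Divide $[n]$ into $O(\sqrt n)$ intervals of length $O(\sqrt n)$. On the $j$-th interval, let $P_j$ be the orthogonal projection onto the span of the identity and the swap of the whole interval. Consider the orthogonal projection
\[Q=\sum_{|J|\leq k}\ \prod_{j\in J}(1-P_j)\prod_{j\notin J}P_j\]
on $\mathcal F$. If $w(A)\leq k$, then all but at most $k$ of the $P_j$ fix $F_A$, so $QF_A=F_A$. Hence $QX_1=X_1$, and
\begin{equation}\label{eq:Q}
\langle\TT_RX,Y\rangle\leq|\langle\TT_RX,QY\rangle|+M.
\end{equation}

Write $QY=\sum_{A,A'}Q(A,A')\langle F_{A'},Y\rangle F_A$, and set $N(Q)=\sum_{A,A'}|Q(A,A')|q^{|A\triangle A'|}$. The quantity $N$ is subadditive, and it is multiplicative under tensor products. By \eqref{eq:gram}, the identity on one site has $N\leq6$. The same formula, with $q$ replaced by the dimension of the $j$-th interval, gives $N(P_j)\leq6$. Thus $N(1-P_j)=q^{O(\sqrt n)}$. There are $2^{O(\sqrt n)}$ sets $J$, and $k$ is constant, so $N(Q)=q^{O(\sqrt n)}$. Finally, \eqref{eq:lip} gives
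\[\langle\TT_RX,F_A\rangle\langle F_{A'},Y\rangle\leq q^{|A\triangle A'|}M.\]
The right side of \eqref{eq:Q} is therefore at most $(N(Q)+1)M$.
\end{proof}

\section{The Line Tension}\label{sec:tension}

\begin{lemma}\label{lem:product}
Let $\Lambda_0\leq\cdots\leq\Lambda_m$ be slices, and let $x_0,\ldots,x_m\in\{0,\ldots,n\}$. Let $\bR_i$ be the variable of the cut $(x_{i-1},x_i)$ of $V_i=U(\Lambda_{i-1},\Lambda_i)$. Let $\bR_0$ be the variable of the cut $[x_0]$ of a fixed unit vector $\psi$. Take these variables to be independent. Then the cut $(x_0,x_m)$ of $V_m\cdots V_1$ satisfies $\bR\preceq\bR_1+\cdots+\bR_m$, and the cut $[x_m]$ of $V_m\cdots V_1\psi$ satisfies $\bR\preceq\bR_0+\cdots+\bR_m$.
\end{lemma}

\begin{proof}
Insert an independent uniformly random Pauli operator $P_i$ on $\HH$ before each $V_i$. Each one-site factor of $P_i$ is absorbed by the next gate on its site, or else it acts on the output. Thus, the law of the spectrum does not change.

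Write $V_i=\sum_rV_i^{(r)}$, where $V_i^{(r)}$ collects the Schmidt terms whose indices $j$ satisfy $\lceil\log j\rceil=r$. These summands are orthogonal, and $V_i^{(r)}$ has Schmidt rank at most $q^r$. The product
\[V_m^{(r_m)}P_m\cdots V_1^{(r_1)}P_1\]
has Schmidt rank at most $q^{r_1+\cdots+r_m}$. We have $\E[P_i^*MP_i]=q^{-n}\tr(M)I$ for every operator $M$. Apply this identity for $i=m,m-1,\ldots,1$ and then average over the gates. We find that distinct products are orthogonal in expectation, and that the displayed product has expected squared Choi norm $\prod_i\PP(\bR_i=r_i)$. Now discard the products with $\sum r_i>r$ and use \eqref{eq:EY}. The second statement follows in the same way after also decomposing $\psi$.
\end{proof}

\begin{proposition}\label{prop:tension}
There is a norm $\sigma$ on $\mathbb R^2$, even in each coordinate, such that
\begin{equation}\label{eq:AEP}
\E|\bR(z)-\sigma(z)|=o(|z|)\qquad\text{as }|z|\to\infty\text{ in }\mathbb L.
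\end{equation}
It satisfies $\sigma(x,u)\geq|x|$. The function $\EE(v)=\sigma(v,1)$ has the properties in the last two sentences of Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:product} to flat slices in a sufficiently long chain. We see that $z\mapsto\E\bR(z)$ is subadditive on $\mathbb L$, and it is Lipschitz by \eqref{eq:move}. Applying Fekete's lemma along rational rays gives a Lipschitz, positively homogeneous, subadditive function $\sigma$ on the closed upper half-plane with $\E\bR(z)=\sigma(z)+o(|z|)$. This function is convex, and it is even in $x$ by reflection symmetry.

Fix $z\in\mathbb L$ and $k\geq1$. Up to a bounded additive error, $\bR(Nz)$ is dominated by a sum of $\lfloor N/k\rfloor$ independent copies of $\bR(kz)$. Use the law of large numbers and then let $k\to\infty$. This gives $\E(\bR(Nz)-N\sigma(z))_+=o(N)$. Because $\E\bR(Nz)=N\sigma(z)+o(N)$, the same bound holds for the negative part. Together with \eqref{eq:move}, this proves \eqref{eq:AEP}.

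To estimate $\sigma$, take $(x,u)\in\mathbb L$ with $u\geq1$, and let $Z$ be the purity of a cut with this displacement. Following the output wall backward using \eqref{eq:wall} gives
\begin{equation}\label{eq:walk}
\E Z=\kappa^{u-1}\sum_{\omega\in\{\pm1\}^{u-1}}q^{-|x+\omega_1+\cdots+\omega_{u-1}|}.
\end{equation}
Jensen's inequality gives $\E\bS\geq-\log\E Z$. For $|s|\leq1$, the bound $q^{-|a|}\leq q^{-sa}$ therefore shows that
\[\sigma(x,u)\geq sx+\Gamma(s)u,\qquad\text{where }\Gamma(s)=-\log\bigl(\kappa(q^s+q^{-s})\bigr).\]
We have $\Gamma(0)=v_2$, $\Gamma(1)=0$, and $\Gamma'(1)=-v_B$. It follows that $\sigma(x,u)\geq\max\{|x|,v_2u\}$ and that $\EE(v)>|v|$ when $|v|<v_B$.

Next, let $x/u\to v>v_B$. Let $W$ be a sum of $u-1$ independent steps that equal $-1$ with probability $\kappa q$ and $1$ with probability $\kappa/q$. Each step has mean $-v_B$. Equation~\eqref{eq:walk} becomes $q^x\E Z=\E q^{2\min\{0,x+W\}}$, which tends to $1$.

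Let $I$ and $O$ be the input and output sites on the left of the cut, so $|O|-|I|=x$. Averaging $\rho_{IO}$ over conjugation by the $q^{2|I|}$ Pauli operators on $I$ shows that $\rho_{IO}\leq q^{|I|}(1\otimes\rho_O)$. By unitarity, $\rho_O$ is maximally mixed, so every $\lambda_j$ is at most $q^{-x}$. The variable $q^x\lambda_{\mathbf j}$ thus lies in $[0,1]$, and its mean $q^x\E Z$ tends to $1$. Hence $\bS-x\to0$ in probability, so $\EE(v)=v$. Continuity and convexity give $\EE(v_B)=v_B$ and $\EE(0)\leq v_B$.

Finally, $\sigma(x,0)=|x|$ by continuity. For fixed $x$, the convex function $u\mapsto\sigma(x,u)$ attains its minimum at $0$, so it is nondecreasing. Setting $\sigma(x,-u)=\sigma(x,u)$ therefore produces a norm.
\end{proof}

\section{Flows}\label{sec:flows}

The following proposition supplies all of our lower bounds. A function is \dfn{$\sigma$-Lipschitz} if it is $1$-Lipschitz for the norm $\sigma$. The gradients of smooth $\sigma$-Lipschitz functions lie in the dual unit ball $K$. Since $\sigma(\pm1,1)=1$, every $(s,\tau)\in K$ satisfies $|s|+|\tau|\leq1$.

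\begin{proposition}\label{prop:flow}
Suppose $(\psi_n)$ has profile $h_0$. Let $G_0\colon[0,1]\times[0,t]\to\mathbb R$ be $\sigma$-Lipschitz, equal to $h_0$ on the bottom side, and constant on each vertical side. Let $B$ be a finite union of intervals, and put
\[a=h_0(0)+\int_B\partial_xG_0(x,t)\,\mathrm dx.\]
For each $a'<a$, the cut $B$ of $U_{\lfloor tn\rfloor}\psi_n$ satisfies $\PP(\bR\leq a'n)\to0$.
\end{proposition}

\subsection{Truncating Along a Chain of Cuts}
The next lemma combines matrix product truncation \cite{VC} with the idea behind Edmonds's greedy algorithm \cite{Edmonds}. Its purpose is to control many crossing cuts using only information about nested ones.

\begin{lemma}\label{lem:chain}
Fix $m$. Let $\varphi\in\HH_1\otimes\cdots\otimes\HH_m$ be a random unit vector depending on $n$. Suppose the cut after the $k$-th factor concentrates at $a_k$ for each $k$, where $a_0=a_m=0$. There is a vector $\widetilde\varphi$, determined by $\varphi$, with $\|\widetilde\varphi\|\leq1$ and $\E\|\varphi-\widetilde\varphi\|^2\to0$, such that the following statements hold with deterministic $o(n)$ terms.
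\begin{enumerate}
\item For all $A\subseteq[m]$, the purity of $\widetilde\varphi$ on the factors in $A$ is at most $q^{-n|\sum_{k\in A}(a_k-a_{k-1})|+o(n)}$.
\item For all $A\subseteq[m]$, the Schmidt rank of $\widetilde\varphi$ across $A$ is at most $q^{n(a_1+\cdots+a_{m-1})+o(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho_k$ be the reduced density matrix on the first $k$ factors. Let $\Pi_k$ be its spectral projection for the interval $[q^{-na_k-r},q^{-na_k+r}]$. By concentration, we can choose $r=o(n)$ so that $\E\|(1-\Pi_k)\varphi\|^2\to0$ for all $k$. Put $\widetilde\varphi=\Pi_1\cdots\Pi_{m-1}\varphi$. Telescoping gives $\|\varphi-\widetilde\varphi\|\leq\sum_k\|(1-\Pi_k)\varphi\|$.

Let $E_k$ be the range of $\Pi_k$, so $E_0=\mathbb C$ and $E_m=\mathbb C\varphi$. Let $M_k\colon E_k\to E_{k-1}\otimes\HH_k$ be the restriction of $\Pi_{k-1}\otimes1$. Then $\widetilde\varphi=M_1\cdots M_m\varphi$. Expanding in bases of the spaces $E_k$, which have dimensions at most $q^{na_k+r}$, proves (2).

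We have $\|M_k\|\leq1$. We may also view $M_k$ as a map $M_k^\flat\colon E_k\otimes\HH_k^*\to E_{k-1}$. Since $\Pi_k\leq q^{na_k+r}\rho_k$, we obtain
\[M_k^\flat(M_k^\flat)^*=\Pi_{k-1}(\tr_{\HH_k}\Pi_k)\Pi_{k-1}\leq q^{na_k+r}\,\Pi_{k-1}\rho_{k-1}\Pi_{k-1}\leq q^{n(a_k-a_{k-1})+2r}.\]
Regard $\widetilde\varphi$ as a map from $\bigotimes_{k\in A}\HH_k^*$ to $\bigotimes_{k\notin A}\HH_k$. It is a composition of the maps $M_k^\flat$ for $k\in A$ and $M_k$ for $k\notin A$, each tensored with an identity. Its squared operator norm is therefore at most $q^{n\sum_{k\in A}(a_k-a_{k-1})+2mr}$. This squared norm is the largest eigenvalue of the reduced density matrix, so it bounds the purity. Replacing $A$ by its complement changes the sign of the sum and preserves the purity. This proves (1).
\end{proof}

\subsection{Flow Through a Square}
A \dfn{square} of size $T$ is the shape between the slices $|x|$ and $2T-|x|$ on a chain with sites $-T+1,\ldots,T$. For a linear function $\ell$ on $\mathbb R^2$, let $\ell^-(x)=\ell(x,|x|)$ and $\ell^+(y)=\ell(y,2T-|y|)$.

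\begin{lemma}\label{lem:square}
Fix $\beta\in(0,1)$ and a linear function $\ell$ whose gradient lies in $K$. Let $U$ be the product of the gates in a square of size $T$. There is an operator $\widetilde U$, determined by $U$, with $\||\widetilde U\rangle\|\leq1$ and $\E\||U-\widetilde U\rangle\|^2\to0$ as $T\to\infty$, such that for large $T$ and all $A$ and $B$,
\[\log Z_{\widetilde U}(A,B)\leq\ell^-[A]-\ell^+[B]+C\beta T\bigl(w(A)+w(B)+1\bigr).\]
Here $C$ is an absolute constant.
\end{lemma}

\begin{proof}
If $\ell=0$, take $\widetilde U=U$. Otherwise, choose $v\in[-1,1]$ to maximize $|\ell(v,1)|/\EE(v)$, and put $\lambda=\ell(v,1)/\EE(v)$. Then $0<|\lambda|\leq1$. Since $\sigma(x,u)=|x|$ when $|x|\geq|u|$, the function $\ell/\lambda$ is at most $\sigma$ everywhere, with equality in the direction $(v,1)$. The bound in Lemma~\ref{lem:chain}(1) involves an absolute value, so it remains true if the absolute value of the sum is replaced by $\lambda$ times the sum. It thus suffices to estimate this sum in the case $\lambda=1$.

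Rescale the square by $1/T$, including in the definitions of $\ell^\pm$. By Proposition~\ref{prop:tension}, with $T$ in the role of $n$, the cut $(x,y)\in[-1,1]^2$ concentrates at
\[f(x,y)=\sigma(y-x,\,2-|x|-|y|)\geq\ell^+(y)-\ell^-(x).\]
Equality holds when $y-x=v(2-|x|-|y|)$. For $v\geq0$, this equation holds along the polygonal path with vertices
\[(-1,-1),\qquad\Bigl(\frac{-2v}{1+v},0\Bigr),\qquad\Bigl(0,\frac{2v}{1+v}\Bigr),\qquad(1,1).\]
For $v<0$, use the path for $|v|$ with its coordinates exchanged. In either case, both coordinates are nondecreasing along the path.

Subdivide the path into finitely many steps from $(x,y)$ to $(x',y')$, each changing both coordinates by at most $\beta$. We will replace each step by two: one adds the input block $(x,x']$, and the other adds the output block $(y,y']$. If we add the output block first, it increases $f$ by
\[f(x,y')-f(x,y)\geq\ell^+(y')-\ell^+(y).\]
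If we add it second, it increases $f$ by
\[f(x',y')-f(x',y)\leq\ell^+(y')-\ell^+(y).\]
In either case, the discrepancy between the two sides is $O(\beta)$. At each step, choose the order that makes this discrepancy opposite in sign to the sum of the earlier ones. All partial sums of discrepancies then remain $O(\beta)$. The two blocks together increase $f$ by exactly the increment of $\ell^+-\ell^-$. Therefore, the partial sums of the increments due to input blocks also agree with those of $-\ell^-$ up to $O(\beta)$.

Apply Lemma~\ref{lem:chain} to $|U\rangle$, with the blocks in the chosen order. If $A$ and $B$ are unions of blocks, then $T$ times the sum in Lemma~\ref{lem:chain}(1) equals
\[\ell^+[B]-\ell^-[A]+O(\beta T)\bigl(w(A)+w(B)+1\bigr)\]
in the original scale. For arbitrary $A$ and $B$, delete the blocks that contain a wall from these sets. This changes $O(\beta T)$ sites per wall and does not increase the number of walls, so \eqref{eq:lip} completes the proof.
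\end{proof}

\subsection{Assembling the Squares}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
We choose a small $\varepsilon>0$, then a much smaller $\alpha>0$, and finally let $n\to\infty$.

\smallskip\noindent\emph{Step 1: Smoothing.}
Extend $G_0$ to $\mathbb R^2$ using the coordinatewise retraction onto its domain, and extend $h_0$ to $\mathbb R$ similarly. The median of $G_0-\varepsilon$, $h_0(x)$, and $G_0+\varepsilon$ is $\sigma$-Lipschitz. It equals $h_0(x)$ on a uniform neighborhood of the complement of $(0,1)\times(0,\infty)$. Mollify it at a sufficiently small scale, and multiply by $1-\varepsilon$. We obtain a function $G$ with bounded derivatives of all orders such that
\begin{itemize}
\item $\nabla G\in(1-\varepsilon)K$ and $|G-G_0|=O(\varepsilon)$;
\item $\int_0^1|\partial_xG(x,0)-h_0'(x)|\,\mathrm dx=O(\varepsilon)$;
\item for some $\varepsilon'>0$, we have $\partial_uG=0$ whenever $u\leq0$ or $x\notin(\varepsilon',1-\varepsilon')$.
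\end{itemize}
Below, constants in terms involving $\alpha$ may depend on $G$ and $t$ but not on $\alpha$ or $n$. We assume $3\alpha<\varepsilon'$.

\smallskip\noindent\emph{Step 2: Dividing the circuit.}
Let $T=2\lfloor\alpha n/2\rfloor$ and $D=\lfloor\alpha^{3/2}n\rfloor$. Define the zigzag slices
\[\Lambda_j(x)=(j-1)T+\operatorname{dist}(x,\,jT+2T\mathbb Z).\]
The shape between $\Lambda_j$ and $\Lambda_{j+1}$ is a row of squares of size $T$, with partial squares possibly occurring at the ends. Let $J=\lfloor(tn-2T)/(T+4D)\rfloor=O(1/\alpha)$. For $0\leq j<J$, translate the $j$-th row upward by $2T+4D(j+1)$, and let $V_j$ be the product of the gates in its complete squares. Grouping the remaining gates gives
\[U_{\lfloor tn\rfloor}=R_JV_{J-1}R_{J-1}\cdots V_0R_0.\]
Here the partial squares of row $j$ are assigned to $R_{j+1}$. All factors are independent. The circuits $R_0,\ldots,R_{J-1}$ are $2D$-deep because the shape between any slice $\Lambda$ and $\Lambda+2$ has one gate at each $x$.

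Let $g_j(x)$ be the average of $nG(x'/n,\Lambda_j(x')/n)$ over the integers $x'$ with $|x'-x|\leq\sqrt n$. The averaging changes values by $O(\sqrt n)$. The increments of $g_j$ lie in $[-1+\varepsilon,1-\varepsilon]$, and consecutive increments differ by $O(n^{-1/2})$. Since $\kappa(q^{1-\varepsilon}+q^{\varepsilon-1})<1$, Lemma~\ref{lem:walls} applies to each $g_j$ for large $n$, with a constant $\theta<1$ depending only on $\varepsilon$ and $q$.

\smallskip\noindent\emph{Step 3: Truncating.}
Apply Lemma~\ref{lem:square} to each complete square, with $\beta=\alpha^2$. For $\ell$, use the linear part of $G$ at the center of the untranslated square, rescaled by $1/n$. Let $\widetilde V_j$ be the resulting approximation to $V_j$. We claim that
\begin{equation}\label{eq:row}
\log Z_{\widetilde V_j}(A,B')\leq g_j[A]-g_{j+1}[B']+\eta\bigl(w(A)+w(B')+1\bigr)
\end{equation}
for all $A,B'\subseteq[n]$, where $\eta=C\alpha^2n$ and $C$ is a sufficiently large constant.

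The purity factors over the squares and the uncovered sites. On each square, the error in the affine approximation to $nG(\cdot/n)$ is $O(\alpha^2n)$. The errors at the left and right corners differ by only $O(\alpha^3n)$, because their quadratic Taylor terms agree. The terms $g_j[A]$ and $g_{j+1}[B']$ telescope within the square. Thus, a square contributes an error $O(\alpha^3n)$, plus $O(\alpha^2n)$ for each wall inside it. A row has $O(1/\alpha)$ squares. At an uncovered site, the operator is the identity, and $g_j$ and $g_{j+1}$ have the same increment, of absolute value at most $1$. These sites contribute no error. This proves \eqref{eq:row}.

Next, apply Lemma~\ref{lem:chain} to $\psi_n$. Use as factors $\HH_L$, a fixed number of consecutive intervals of length at most $\alpha^2n$, and $\HH_R$. Call the resulting vector $\varphi_0$. Using \eqref{eq:lip} to round sets to unions of these intervals, and using the second property of $G$, we obtain the case $j=0$ of the estimate
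\begin{equation}\label{eq:induct}
\log\E Z_{\varphi_j}(A)\leq-nh_0(0)-g_j[A]+\eta\,w(A)+e_j\qquad\text{for all }A\subseteq[n],
\end{equation}
with $e_0=O(\varepsilon n)+O(\eta)$. We may enlarge $C$ here if necessary.

\smallskip\noindent\emph{Step 4: Induction.}
Put $\varphi_{j+1}=\widetilde V_jR_j\varphi_j$. Since $\eta$ has order $\alpha^2n$ and $D$ has order $\alpha^{3/2}n$, we can take $\alpha$ small enough that $q^\eta\leq\theta^{-D/2}$. Write $R_j=R''R'$, where both factors are $D$-deep. Lemma~\ref{lem:walls} now absorbs the errors attached to walls. Applied to \eqref{eq:induct} and \eqref{eq:row}, with opposite signs, it gives
\begin{align*}
\log\E Z_{R'\varphi_j}(A)&\leq-nh_0(0)-g_j[A]+e_j,\\
\log\E Z_{\widetilde V_jR''}(A,B')&\leq g_j[A]-g_{j+1}[B']+\eta\bigl(w(B')+1\bigr).
\end{align*}
The sum of the right sides does not depend on $A$. Proposition~\ref{prop:glue}, with $\psi=\varphi_j$, $R=R'$, and $V=\widetilde V_jR''$, therefore proves \eqref{eq:induct} for $j+1$ with $e_{j+1}=e_j+\eta+o(n)$. Consequently, $e_J=O(\varepsilon n)+O(\alpha n)$.

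Put $\widetilde\psi=R_J\varphi_J$. Lemma~\ref{lem:walls} with depth $0$ shows that $\widetilde\psi$ also satisfies \eqref{eq:induct} with $j=J$. Since $\Lambda_J/n=t+O(\sqrt\alpha)$ uniformly, we conclude that
\begin{equation}\label{eq:final}
\tfrac1n\log\E Z_{\widetilde\psi}(B)\leq-a+O(\varepsilon)+O(\sqrt\alpha).
\end{equation}
The implied constants may now also depend on $B$.

\smallskip\noindent\emph{Step 5: Removing the truncations.}
Averaging conjugation by $R_j$ makes the chain maximally mixed when $j<J$. Hence, for any operator $V$ independent of $(R_j,\varphi_j)$,
\[\E\|VR_j\varphi_j\|^2=\E\||V\rangle\|^2\ \E\|\varphi_j\|^2.\]
Taking $V=\widetilde V_j$ shows inductively that $\E\|\varphi_j\|^2\leq1$. Taking $V=V_j-\widetilde V_j$ shows that $\E\|V_jR_j\varphi_j-\varphi_{j+1}\|^2\to0$, since the number of squares is bounded as $n\to\infty$. The true gates are unitary, so telescoping gives $\E\|\psi-\widetilde\psi\|^2\to0$, where $\psi=U_{\lfloor tn\rfloor}\psi_n$.

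Let $\Pi$ project onto the first $q^{\lfloor a'n\rfloor}$ Schmidt vectors of $\psi$ on one side of the cut $B$. By the Cauchy--Schwarz inequality,
\[\|\Pi\psi\|\leq\|\psi-\widetilde\psi\|+\bigl(q^{a'n}Z_{\widetilde\psi}(B)\bigr)^{1/4}.\]
If $\varepsilon$ and then $\alpha$ are small enough, \eqref{eq:final} shows that the right side tends to $0$ in probability. Therefore, $\PP(\bR\leq a'n)=\E\|\Pi\psi\|^2\to0$.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\EE$ from Proposition~\ref{prop:tension}, and define $h_t$ by \eqref{eq:main}. We first prove the upper bound. The circuit does not change the spectra of the cuts $\emptyset$ and $[n]$. Hence \eqref{eq:move} gives the bounds $h_0(0)+y$ and $h_0(1)+1-y$.

For $x,y\in(0,1)$, divide the segment from $(x,0)$ to $(y,t)$ into finitely many equal pieces, short enough that their tilted rectangles lie inside $(0,1)\times\mathbb R$. Lemma~\ref{lem:product} and \eqref{eq:AEP} show that the cut $[0,y]$ satisfies
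\[\bR/n\leq h_0(x)+\sigma(y-x,t)+o(1)\]
with probability tending to $1$. By continuity, this yields the remaining bound in \eqref{eq:main}.

For the lower bound, put $G_0(y,u)=h_u(y)$. This is a minimum of $\sigma$-Lipschitz functions, so it is $\sigma$-Lipschitz. Because $h_0$ is $1$-Lipschitz and $\sigma(x,u)\geq|x|=\sigma(x,0)$, it has the boundary values required in Proposition~\ref{prop:flow}. Apply that proposition with $B=[0,y]$, for which $a=h_t(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intervals}]
Put $c=v_Et$. By Theorem~\ref{thm:main}, each cut $[0,y]$ concentrates at a value that is at most $c$. Given a union of cells $A$, apply Lemma~\ref{lem:chain}(2) with the components of $A$ and of its complement as factors. Together with \eqref{eq:EY} and \eqref{eq:move}, this gives the upper bound $c\,w(A)+|A\triangle B|$.

For the lower bound, form a network whose vertices are the cells, a source, and a sink. Join consecutive cells by an undirected edge of capacity $c$. Join the source to each cell in $B$, and join each other cell to the sink, by an edge whose capacity is the length of the cell. By the max-flow min-cut theorem, the value of a maximum flow is the minimum in the theorem.

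At each point between consecutive cells, let $\phi$ be the net rightward flow. Set $\phi(0)=\phi(1)=0$ and interpolate linearly. Then $\phi$ is $1$-Lipschitz, $|\phi|\leq c$, and $\int_B\phi'$ is the value of the flow. Define $G_0$ to be $\phi$ on the top side of $[0,1]\times[0,t]$ and $0$ on the other three sides. This function is $\sigma$-Lipschitz because $\sigma(x,u)\geq|x|$ and $\sigma(x,t)\geq c$. By McShane's extension theorem, it has a $\sigma$-Lipschitz extension to the rectangle. Now apply Proposition~\ref{prop:flow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:permuton}]
Fix $x\in[0,1]$. Let $\psi_n$ be the Choi vector of the identity, with its first $\lfloor xn\rfloor$ input sites placed in $\HH_L$ and its other input sites placed in $\HH_R$. Its profile is $h_0(y)=|y-x|$. By the triangle inequality for $\sigma$, formula \eqref{eq:main} gives $h_t(y)=d_t(x,y)$. Thus, the height functions converge pointwise in probability. They are uniformly Lipschitz, so the permutons converge in probability as well.

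It remains to show that $d_{t+t'}(x,y)=\min_\gamma(d_t(x,\gamma)+d_{t'}(\gamma,y))$. Apply Theorem~\ref{thm:main} to the formula for $d_t$, or check the identity directly as follows. The triangle inequality and the bound $\sigma(x,u)\geq|x|$ show that every sum on the right is at least $d_{t+t'}(x,y)$. The choices $\gamma=0$, $\gamma=1$, and $\gamma=(t'x+ty)/(t+t')$ give the reverse inequality. In terms of height functions, this identity is \eqref{eq:star}.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

\subsection{The Shape of the Line Tension}
We constructed $\EE$ by subadditivity, and we do not have a formula for it on $(-v_B,v_B)$. The membrane picture of \cite{JHN} also predicts that the graph of $\EE$ is tangent to the diagonal at $v_B$. We have proved that it first meets the diagonal there, but we have not proved tangency or strict convexity.

\subsection{Fluctuations}
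Our results are laws of large numbers. The prediction of \cite{NRVH} that the entropy has Kardar--Parisi--Zhang fluctuations of order $n^{1/3}$ lies beyond these methods, in part because \eqref{eq:AEP} comes without a rate. Even a power-saving error term in Theorem~\ref{thm:main} would be interesting.

\end{document}
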